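\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[mathscr]{euscript}
\usepackage[hidelinks]{hyperref}

\newcommand\cO{\mathscr{O}}
\newcommand\cK{\mathscr{K}}
\newcommand\cR{\mathscr{R}}
\def\bC{\mathbf{C}}
\def\bZ{\mathbf{Z}}
\def\Gm{\mathbf{G}_m}
\newcommand\frg{\mathfrak{g}}
\newcommand\frh{\mathfrak{h}}
\newcommand\frb{\mathfrak{b}}
\newcommand\frt{\mathfrak{t}}
\newcommand\dG{\check{G}}
\newcommand\dT{\check{T}}
\newcommand\dM{\check{M}}
\newcommand\dg{\check{\mathfrak{g}}}
\newcommand\dx{\check{x}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PGL}{PGL}
\newcommand\detV{\operatorname{det}_V}

\swapnumbers
\theoremstyle{plain}
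\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\numberwithin{equation}{section}

\title{Plancherel algebras are hyperspherical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Plancherel algebra of a smooth affine spherical variety with connected generic Borel stabilizer is the ring of functions on a smooth symplectic variety, hyperspherical for the Langlands dual group. This was conjectured by Ben-Zvi, Sakellaridis, and Venkatesh as part of relative Langlands duality. The proof localizes in the equivariant parameters and uses no classification.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected complex reductive group, $B$ a Borel, and $\dG$ the Langlands dual group. Write $\cO \coloneqq \bC[[z]]$ and $\cK \coloneqq \bC((z))$. Let $X$ be a smooth affine spherical $G$-variety. By \cite{Lu73} it has the form $G \times^H V$, for a reductive subgroup $H$ and a representation $V$. We assume that points of the open $B$-orbit have connected stabilizer in $B$. Under this condition $T^*X$ is hyperspherical, see Section 3.7 of \cite{BZSV}.

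The Plancherel algebra $A$ of \cite{BZSV} records the morphisms from the basic sheaf on $X(\cK)/G(\cO)$ to its Hecke translates. It is a graded commutative Poisson algebra with a Hamiltonian $\dG$-action. Its spectrum $\dM \coloneqq \Spec A$ is also called the S-dual of $T^*X$, see \cite{Na}.

\subsection{The dual variety}
Consider a smooth irreducible affine Hamiltonian $\dG$-variety, with a commuting $\Gm$-action that scales the symplectic form and the moment map $\mu$ with weight 2. Following Section 3.5 of \cite{BZSV}, it is \emph{hyperspherical} if
\begin{enumerate}
\item its invariant rational functions Poisson commute,
\item its generic stabilizer is connected,
\item the image of $\mu$ meets the nilpotent cone,
\item the $\Gm$-action is neutral.
\end{enumerate}
Neutrality concerns a point $\dx$ of the closed $\dG \times \Gm$-orbit. It asks that $e = \mu(\dx)$ extend to an $\mathfrak{sl}_2$-triple $(e,h,f)$ centralized by the stabilizer of $\dx$, and that the twisted action $s \mapsto h(s)^{-1} s$ fix $\dx$ and have weight 1 on the symplectic normal space to the orbit.

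Section 8.1 of \cite{BZSV} conjectures that $\dM$ is hyperspherical, and predicts which hyperspherical variety it is. We prove the first assertion. The main issue is smoothness, since $\dM$ is constructed like a Coulomb branch and these are usually singular.

\begin{theorem}\label{Main}
The scheme $\dM$ is a smooth variety, its Poisson structure is symplectic, and it is hyperspherical.
\end{theorem}

Let $\Gamma$ be the monoid of highest weights of $\bC[X]$. Let $L$ be the standard Levi whose simple coroots are those orthogonal to $\Gamma$. Let $\dT_X \subset \dT$ be the subtorus with coweight lattice $\bZ\Gamma$, and $(e,h,f)$ be a principal triple of $\check{L}$.

\begin{theorem}\label{Structure}
There are a reductive subgroup $\dG' \subset \dG$, centralizing $(e,h,f)$ and with maximal torus $\dT_X$, and a symplectic representation $E$ of $\dG'$, such that
\[\dM \simeq \dG \times^{\dG'} \big(E \oplus (\dg^e/\dg')^*\big).\]
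\end{theorem}

The triple and the torus are the ones predicted in \cite{BZSV}. We do not prove in general that the roots of $\dG'$ and the weights of $E$ agree with the combinatorial recipe given there. In examples they can be read off from the function
\begin{equation}\label{Delta}
\Delta(\lambda) \coloneqq \sum_{\alpha \in \Phi_G^+} |\langle \alpha, \lambda \rangle| - 2 \sum_{\beta \in \Phi_H^+} |\langle \beta, \lambda \rangle| + \sum_{\chi} |\langle \chi, \lambda \rangle|
\end{equation}
on coweights of $H$, where $\chi$ runs over the weights of $V$ with multiplicity. Write $F^{\lambda}$ for the irreducible representation of $\dG$ with extremal weight $\lambda$.

\begin{corollary}\label{Linear}
If $\Delta(\lambda) > 0$ for all $\lambda \neq 0$, then $\dM$ is the symplectic vector space $\bigoplus F^{\lambda}$, summed over the dominant coweights of $H$ with $\Delta(\lambda) = 1$.
\end{corollary}

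\subsection{Earlier work}
The Plancherel algebra was previously calculated one family at a time. These include the group \cite{BF}, mirabolic \cite{BFGT}, orthosymplectic \cite{BFT22}, and quaternionic \cite{CMNO} cases. See \cite{BFT26} for a recent list and \cite{Me} for further progress. Devalapurkar \cite{De} studies homogeneous varieties of rank one, and gives a conditional criterion using regular centralizers. Many of these papers also prove an equivalence of categories, which we do not address. Nor do we treat twisted cotangent bundles.

The character of $A$ is governed by the unramified Plancherel formula, established for large classes of $X$ in \cite{Sa, SW}. We do not use that formula. However, the idea of slicing by semi-infinite orbits in general position comes from \cite{GN, SW}.

\subsection{Proof outline}
We follow the strategy by which Taylor \cite{Ta} calculates endomorphisms of the universal big tilting sheaf. That algebra is free over the functions on a torus. Localizing on the torus replaces $G$ by a smaller group, and Hartogs' lemma shows that nothing goes wrong on the omitted locus. Similar localizations on the affine Grassmannian appear in \cite{BF, BFN18, GR}.

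Here $A$ is free over $H^*_H(\mathrm{pt})$. Near a semisimple element $t \in \frh$, the variety $\dM$ is induced from the dual of the fixed point triple $(G^t, H^t, V^t)$. So by induction $\dM$ is smooth and symplectic away from the fiber over $t = 0$.

Smoothness cannot be tested in codimension 1, so we need a substitute for Hartogs' lemma. The bad locus is preserved by Hamiltonian flows, and we show that the zero fiber contains no Poisson subvariety. If the closed orbit is not a point, this follows from the slice theorem. If it is a point, we use a minimal parabolic to construct a Poisson map from $\dM$ to a symplectic representation with a nonconstant invariant. This last step is where connected stabilizers are needed.

\section{The Plancherel algebra}
Here we define $A$ and show that it is free over the equivariant parameters. For standard facts on spherical varieties we refer to \cite{Ti}.

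\subsection{Admissible triples}
Let $Y \coloneqq V \times G/B$. The $H$-orbits on $Y$ correspond to the $B$-orbits on $X$, with isomorphic stabilizers. Call $(G,H,V)$ \emph{admissible} if $H$ has an open orbit on $Y$ with connected stabilizer. This restates our hypothesis. It implies that $H$ is connected and has finitely many orbits on $Y$.

Let $T_H \subset H$ be a maximal torus, with Weyl group $W$, and let $R \coloneqq \bC[\frt_H]$. For $t \in \frt_H$, a superscript $t$ denotes the fixed points of the smallest subtorus whose Lie algebra contains $t$.

\begin{lemma}\label{Heredity}
For every $t \in \frt_H$ the triple $(G^t, H^t, V^t)$ is admissible. For generic $t$ it equals $(T, T_H, 0)$, where $T$ is a maximal torus of $G$.
\end{lemma}
\begin{proof}
First we show that all stabilizers $H_y$ are connected. A $B$-orbit has connected stabilizer if and only if the weights of its semi-invariant functions form a saturated sublattice of the weight lattice. If $X' \subset X$ is a $G$-orbit closure, the highest weights of $\bC[X']$ form a face of the normal monoid $\Gamma$. They therefore generate a saturated sublattice of $\bZ\Gamma$. Hence the open $B$-orbit of $X'$ has connected stabilizer.

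For the remaining orbits use descending induction on dimension. There is a minimal parabolic $P$ such that, writing $\overline{y}$ for the image of $y$ in $V \times G/P$, the point $y$ is not in the open $H_{\overline{y}}$-orbit of the fiber $\mathbf{P}^1$. That open orbit is connected, and by induction has connected stabilizer. So $H_{\overline{y}}$ is connected. It fixes each of the finitely many other points, and therefore $H_y = H_{\overline{y}}$.

Each component of $Y^t$ is the product of $V^t$ with the flag variety of $G^t$. For $y \in Y^t$, comparing tangent spaces shows that $H^t y$ is open in $(Hy)^t$. So $H^t$ has finitely many orbits on $Y^t$. The stabilizer $(H_y)^t$ is the centralizer of a torus in a connected group, hence is connected. For generic $t$ the group $H^t = T_H$ acts trivially on $Y^t$, so the components are points.
\end{proof}

\subsection{Definition}
For a representation $F$ of $\dG$, let $\IC_F$ be the perverse sheaf on the affine Grassmannian $\Gr_G$ with cohomology $F$, see \cite{MV}. Let
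\[\cR \coloneqq \{(\gamma, v) \in \Gr_H \times V(\cO) : \gamma^{-1} v \in V(\cO)\} \; \subset \; \Gr_G \times V(\cO).\]
Over the support of $\IC_F$ this closed condition depends on only a finite jet of $v$. Using equivariant cohomology with supports in $\cR$, define
\[A_F \coloneqq H^*_{H, \cR}(\Gr_G \times V(\cO), \IC_F \boxtimes \bC) \quad \text{and} \quad A \coloneqq \bigoplus_{F \text{ irreducible}} A_F \otimes F^*.\]
In the language of \cite{BFN19}, this is the cohomology of the $!$-tensor product of two commutative ring objects on $\Gr_H$. One is attached to $(H,V)$, and the other is the $!$-restriction of the regular sheaf. Thus $A$ is a commutative algebra, with the usual sign convention for the Satake category. We regard elements of $A_F$ as \emph{covariants}, meaning equivariant maps $\dM \rightarrow F$. In particular $A^{\dG} = R^W$, which gives a map $\dM \rightarrow \frt_H/W$.

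The product can be calculated by fusion, see Lonergan's appendix to \cite{BFN19}. It is therefore respected by the following operations, which all extend over the Beilinson--Drinfeld Grassmannian: restricting the equivariance, enlarging the group that defines the support, and restricting to a subrepresentation of $V$. Compare Section 5 of \cite{BFN18}.

\subsection{Freeness}
For a coweight $\lambda$ of $H$, let $d_G(\lambda)$ and $d_H(\lambda)$ be the dimensions of the orbits $\Gr_G^{\lambda}$ and $\Gr_H^{\lambda}$ through $z^{\lambda}$. Put $d_V(\lambda) \coloneqq \sum \max(\langle \chi, \lambda\rangle, 0)$ and $\detV(\lambda) \coloneqq \sum \langle \chi, \lambda \rangle$. Then
\[\Delta = d_G - 2d_H + 2d_V - \detV.\]
The function $\detV$ depends only on the component of $\Gr_H$. We grade $A$ by the cohomological degree minus $\detV$. This defines the $\Gm$-action on $\dM$.

Fix a Weyl invariant Euclidean norm on the coweights of $G$. Orbits in the boundary of $\Gr_H^{\lambda}$ have smaller norm, so they lie in the boundary of $\Gr_G^{\lambda}$.

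\begin{lemma}\label{Free}
The $R^W$-module $A_F$ is free. Its filtration by support has graded pieces $H^*_{H^{\lambda}}(i_{\lambda}^! \IC_F)$, indexed by dominant coweights of $H$, with degrees raised by $\Delta(\lambda) - d_G(\lambda)$.
\end{lemma}
\begin{proof}
Here $i_{\lambda}$ is the inclusion of $z^{\lambda}$. Over $\Gr_H^{\lambda}$, the space $\cR$ is a subbundle of codimension $d_V(\lambda)$ in the trivial bundle $V(\cO)$. The Thom isomorphism gives the stated contribution. For irreducible $F$ all costalks of $\IC_F$ have the same parity. Hence the contributions are free and the connecting maps vanish.
\end{proof}

The costalk lies in degrees at least $d_G(\lambda)$, with equality for irreducible $F$ only if $F = F^{\lambda}$. So the $\lambda$ piece lies in degrees at least $\Delta(\lambda)$. Its lowest part is spanned by a covariant
\[r^{\lambda}: \dM \rightarrow F^{\lambda} \quad \text{of degree } \Delta(\lambda).\]
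We choose $r^{\lambda}$ to be supported over the closure of $\Gr_H^{\lambda}$, and to restrict to the Thom class over $\Gr_H^{\lambda}$. We use the same covariant for all $H$-conjugates of $\lambda$.

\section{Localizing the Plancherel algebra}
Here we describe $\dM$ near a point $t \in \frt_H$, and show that being smooth and symplectic can be checked on the smaller triple.

\subsection{Passing to a Levi}
Let $\dM_t$ be the dual of $(G^t, H^t, V^t)$, with its action of the Levi $\dG_t \subset \dG$ dual to $G^t$. Let $W_t$ be the Weyl group of $H^t$. The map $\frt_H/W_t \rightarrow \frt_H/W$ is \'etale at $t$.

\begin{proposition}\label{Levi}
Over the local ring of $\frt_H/W_t$ at $t$, there is a $\dG$-equivariant isomorphism
\[\dM \times_{\frt_H/W} \frt_H/W_t \; \simeq \; \dG \times^{\dG_t} \dM_t.\]
\end{proposition}
\begin{proof}
Choose a parabolic with Levi $G^t$. Its constant term functor is $!$-restriction to the Grassmannian of the parabolic, followed by $*$-pushforward to $\Gr_{G^t}$. Up to a shift on each component it sends $\IC_F$ to the sheaf of $F|_{\dG_t}$, and it is monoidal by fusion, see Section 5.3 of \cite{BD}. It receives a map from $!$-restriction to $\Gr_{G^t}$. In $H^t$-equivariant cohomology we obtain maps
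\[A_F(G,H,V) \leftarrow A_F(G,H^t,V) \rightarrow A_F(G,H^t,V^t) \rightarrow A_F(G^t,H^t,V^t).\]
All three are compatible with fusion, so they respect products. (The shifts can at most twist the product by a sign cocycle on $\pi_1(G^t)$. Both products are commutative, so this cocycle is removed by rescaling.)

The cones of the first and third maps are equivariant cohomologies of spaces without $t$-fixed points. They vanish near $t$ by the localization theorem. On the graded pieces of Lemma \ref{Free}, the second map multiplies by a product of weights of $V/V^t$, which is a unit at $t$.
\end{proof}

\begin{lemma}\label{Central}
Let $C \subset H$ be a torus that is central in $G$ and acts trivially on $V$. Then $(G/C, H/C, V)$ is admissible. Writing $\dM_1$ for its dual and $\dG_1 \subset \dG$ for the group dual to $G/C$, we have
\[\dM \simeq (\dG \times^{\dG_1} \dM_1) \times \Lie C.\]
\end{lemma}
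\begin{proof}
Admissibility is clear. Dividing by $C$ replaces $\Gr_G$ and $\cR$ by their quotients under the free action of the coweight lattice of $C$. Pushforward along the quotient corresponds to restriction to $\dG_1$. Since $C$ acts trivially on these spaces, $C$-equivariance only tensors the cohomology with $\bC[\Lie C]$.
\end{proof}

\subsection{The generic chart}
Let $\dT' \coloneqq \ker(\dT \rightarrow \dT_H)$, which is connected because $T_H$ is a subtorus of $T$. The dual of $(T, T_H, 0)$ is $\dT_H \times \frt_H$. So Proposition \ref{Levi} gives
\begin{equation}\label{Chart}
\dM \times_{\frt_H/W} \frt_H \; \simeq \; \dG/\dT' \times \frt_H \quad \text{generically over } \frt_H.
\end{equation}
By freeness $A$ is a domain. The value of a covariant $a \in A_F$ at $(1,t)$ is a sum of weight vectors $a_{\nu}(t) \in F_{\nu}$, indexed by coweights of $T_H$. By construction $a_{\nu}$ is the contribution of the fixed point $z^{\nu}$.

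The next argument is modeled on the proof of finite generation in \cite{BFN18}.

\begin{lemma}\label{FiniteType}
The algebra $A$ is finitely generated.
\end{lemma}
\begin{proof}
Ginzburg and Riche \cite{GR} identify the sum of the $T$-equivariant costalks of the regular sheaf with $\bC[T^*(\dG/\check{N})]$, and prove that this algebra is finitely generated. Let $D = \bigoplus D_{\lambda}$ be the sum of the $T_H$-equivariant costalks at the coweights of $T_H$. It is a quotient of the $\dT'$-invariants of that algebra, so it is finitely generated.

The leading coefficient $a \mapsto a_{\lambda}$ identifies the $\lambda$ piece of $A$ with
\[\varepsilon_{\lambda} D_{\lambda}^{W_{\lambda}}, \quad \text{where} \quad \varepsilon_{\lambda} \coloneqq \prod_{\chi} \chi^{\max(\langle \chi, \lambda \rangle, 0)} \prod_{\beta \in \Phi_H^+} \beta^{-\langle \beta, \lambda \rangle}.\]
Leading coefficients multiply. The weights of $V$ cut the dominant chamber into finitely many rational cones, on each of which $\varepsilon_{\lambda}$ is multiplicative. Over one such cone, $\bigoplus D_{\lambda}$ is finitely generated and is integral over $\bigoplus D_{\lambda}^{W_{\lambda}}$. The latter is finitely generated by the Artin--Tate lemma. Hence so are the associated graded of $A$ and $A$ itself.
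\end{proof}

\subsection{The Poisson structure}
Loop rotation deforms $A$ to an associative algebra, flat over $\bC[\hbar]$ by the parity argument of Lemma \ref{Free}. This gives an invariant Poisson bracket of degree $-2$. We use two of its properties, up to signs that will not matter.

First, under the monoidal equivalence of \cite{BF} the regular sheaf corresponds to $\hbar$-differential operators on $\dG$. Its costalk at the base point is the enveloping algebra, which is a quantum moment map. So $\dM$ has a moment map $\mu \in A_{\dg^*}$ of degree 2, supported over the base point. It pulls an invariant polynomial back to its restriction to $\frt_H$.

Second, left and right multiplication by $Q \in R^W$ act at the fixed point $z^{\nu}$ by $Q(t)$ and $Q(t + \hbar \nu)$. Therefore
\begin{equation}\label{Bracket}
\{Q, a\}_{\nu} = (\partial_{\nu} Q) \, a_{\nu}.
\end{equation}

\begin{lemma}\label{Liouville}
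The bracket is generically nondegenerate. In the chart \eqref{Chart} its Liouville form is $\prod_{\alpha \in \Phi_G^+} \alpha(t) \, dg \, dt$, where $dg$ is an invariant volume form on $\dG/\dT'$.
\end{lemma}
\begin{proof}
Since $\mu$ is supported over the base point, $\mu(1,t)$ lies in the zero weight space $\frt \subset \dg^*$. It is Weyl conjugate to $t$. The tangent space at $(1,t)$ is the sum of the root spaces, $\Lie \dT_H$, and $\frt_H$.

By \eqref{Bracket} the Poisson bivector maps $\frt_H^*$ identically to $\Lie \dT_H$. For a root vector $e_{\alpha}$ of $\dg$ it maps $d\langle \mu, e_{\alpha} \rangle$ to $e_{\alpha}$, and this covector is $\pm \alpha(\mu(1,t))$ times the basis vector dual to $e_{-\alpha}$. By skew symmetry the Pfaffian is a constant multiple of $\prod_{\alpha > 0} \alpha(t)^{-1}$.
\end{proof}

\begin{corollary}\label{Transfer}
If $\dM_t$ is smooth and symplectic, then so is $\dM$ at every point over $t$. In Lemma \ref{Central}, if $\dM_1$ is smooth and symplectic then so is $\dM$.
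\end{corollary}
\begin{proof}
Smoothness follows from Proposition \ref{Levi}. The Liouville form of $\dM_t$ induces a nowhere vanishing invariant volume form on $\dG \times^{\dG_t} \dM_t$. Apply Lemma \ref{Liouville} to both triples. The two charts differ by right translations from the normalizer of $\dT'$, which preserve $dg$ up to sign. So the ratio of the two volume forms is a constant times the product of the positive roots outside $G^t$. This is a unit at $t$. The second assertion is proved in the same way.
\end{proof}

\section{The closed orbit}
Here we find a point on the unique closed $\dG$-orbit over $0 \in \frt_H/W$. We slice the Grassmannian by the semi-infinite orbits of a Borel in general position with respect to $H$.

\subsection{Semi-infinite orbits}
Choose $B$ and $v \in V$ so that $y \coloneqq (v, B)$ lies in the open $H$-orbit. Then $x \coloneqq [1,v] \in X$ lies in the open $B$-orbit, $B_x = H_y$, and
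\begin{equation}\label{Tangent}
\frh/\frb_x \simeq V \oplus \frg/\frb \quad \text{as representations of } B_x.
\end{equation}
Let $N \subset B$ be the unipotent radical. By the local structure theorem of \cite{BLV}, we can rechoose $T \subset B$ so that $B_x = T_x (N \cap L)$, where $T_x \subset T$ is the subtorus with coweight lattice $\Gamma^{\perp}$.

Let $S_{\nu} \coloneqq N(\cK) z^{\nu}$. We use the following facts from Section 3 of \cite{MV}.
\begin{enumerate}
\item[-] The closure $\overline{S}_{\nu}$ is the union of the $S_{\nu'}$ with $\nu' \leq \nu$, and the boundary is a hyperplane section.
\item[-] The intersection $S_{\nu} \cap \Gr_G^{\lambda}$ has dimension $\frac{1}{2} d_G(\lambda) + \langle \rho, \nu \rangle$ if $\nu$ is a weight of $F^{\lambda}$, and is empty otherwise. Moreover $S_{\lambda}$ meets the closure of $\Gr_G^{\lambda}$ in the affine space $N(\cO)z^{\lambda}$.
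\item[-] The weight space $F_{\nu}$ lies in cohomological degree $\langle 2\rho, \nu \rangle$. In that degree, projection onto $F_{\nu}$ is restriction to $\overline{S}_{\nu}$. The weight decomposition does not depend on $T \subset B$.
\end{enumerate}

Let $\Gr^x \coloneqq \{\gamma \in \Gr_H : \gamma^{-1} v \in V(\cO)\}$ be the fiber of $\cR$ over $v$. If $nz^{\nu} \in \Gr^x$ then $z^{-\nu} n^{-1} x \in X(\cO)$. On this arc the highest weight function of weight $\omega$ has valuation $\langle \omega, \nu \rangle$. Therefore
\begin{equation}\label{Cone}
\Gr^x \cap S_{\nu} \neq \emptyset \quad \text{implies} \quad \langle \omega, \nu \rangle \geq 0 \text{ for all } \omega \in \Gamma.
\end{equation}

\subsection{Two points of the zero fiber}
Forgetting supports and equivariance gives maps $A_F \rightarrow H^*(\Gr_G, \IC_F) = F$ that respect products. They are evaluation at a point $\dx_1 \in \dM$ over $0$. Under the equivalence of \cite{BF} cohomology corresponds to the Kostant slice, so $\mu(\dx_1)$ is the standard principal nilpotent.

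Since $V(\cO)$ is contractible, $a(\dx_1)$ can be calculated by restricting to $v$. So it comes from a class supported on $\Gr^x$. If its $\nu$ component is nonzero, then that support meets $S_{\nu'}$ for some $\nu' \leq \nu$. Elements of $\Gamma$ are dominant, so \eqref{Cone} gives $\langle \omega, \nu \rangle \geq 0$.

Choose $\omega_0$ in the relative interior of $\Gamma$ and view it as a coweight of $\dT$. Then the limit
\[\dx_0 \coloneqq \lim_{s \rightarrow 0} \omega_0(s) \dx_1\]
exists, and $a(\dx_0)$ is the part of $a(\dx_1)$ with weights in $\Gamma^{\perp}$. In particular $\dT_X$ fixes $\dx_0$, and $e \coloneqq \mu(\dx_0)$ is the standard principal nilpotent of $\check{L}$. Put $h \coloneqq 2\rho_L$.

\begin{proposition}\label{Closed}
The orbit $\dG \dx_0$ is closed, the stabilizer of $\dx_0$ in $\dT$ is $\dT_X$, and $s \cdot \dx_0 = h(s) \dx_0$ for $s \in \Gm$.
\end{proposition}
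\begin{proof}
The weights that occur in the vectors $a(\dx_0)$ form a submonoid of $\Gamma^{\perp}$. It contains the simple coroots of $L$, because they occur in $e$. It contains the $L$-antidominant elements of $\Gamma^{\perp}$ by Lemma \ref{Antidominant} below. So it is all of $\Gamma^{\perp}$. Hence $\dT \dx_0$ is closed with stabilizer $\dT_X$.

Let $\Gm$ act for the moment by the cohomological grading. Then $\dx_0$ is fixed by the torus $\{(2\rho(s)^{-1}, s)\} \subset \dG \times \Gm$, whose centralizer is $\dT \times \Gm$. Luna's criterion \cite{Lu75} says that a point fixed by a reductive subgroup has closed orbit if its orbit under the centralizer is closed. Thus $\dG \dx_0$ is closed.

For the last assertion, let $a$ be homogeneous and supported over one component of $\Gr_H$. Suppose that $a(\dx_0)$ has a nonzero $\nu$ component. Then the component contains a point $nz^{\nu'} \in \Gr^x$ with $\nu' \leq \nu$. By \eqref{Cone}, $\nu - \nu'$ is a sum of coroots of $L$ and $\nu' \in \Gamma^{\perp}$.

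All highest weight functions are units on the arc $z^{-\nu'} n^{-1} x$. So it stays in the open $B$-orbit, and equals $bx$ for some $b \in B(\cO)$. Thus $nz^{\nu'}b \in B_x(\cK)$, and our component is the one containing $z^{\nu'}$. Taking determinants in \eqref{Tangent} gives $\detV = 2\rho - 2\rho_L$ on $T_x$. Therefore $a$ has degree
\[\langle 2\rho, \nu \rangle - \langle 2\rho - 2\rho_L, \nu' \rangle = \langle h, \nu \rangle. \qedhere\]
\end{proof}

\begin{lemma}\label{Antidominant}
If $\lambda \in \Gamma^{\perp}$ is $L$-antidominant, then the $\lambda$ component of $r^{\lambda}(\dx_1)$ is nonzero.
\end{lemma}
\begin{proof}
View $\lambda$ as a coweight of $T_x \subset H$. It has no positive weights on $\frb_x$. Summing the positive weights in \eqref{Tangent} gives
\[d_H(\lambda) = d_V(\lambda) + \tfrac{1}{2} d_G(\lambda) - \langle \rho, \lambda \rangle.\]
So inside $\Gr_G^{\lambda} \times V(\cO)$, the part of $\cR$ over $\Gr_H^{\lambda}$ has codimension equal to the dimension of $N(\cO)z^{\lambda} \times \{v\}$.

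Suppose that $\Gr^x$ meets $S_{\nu}$ inside the closure of $\Gr_H^{\lambda}$, with $\nu \leq \lambda$. By \eqref{Cone}, $\lambda - \nu$ is a sum of positive coroots of $L$. Antidominance gives $|\nu| > |\lambda|$ unless $\nu = \lambda$. But $\nu$ is a weight of $F^{\lambda}$, so $\nu = \lambda$.

Thus the support of $r^{\lambda}(\dx_1)$ meets $\overline{S}_{\lambda}$ in a projective subvariety of the affine space $N(\cO)z^{\lambda}$. This is a finite subset of $\Gr_H^{\lambda}$ containing $z^{\lambda}$. The $\lambda$ component is the sum of the local intersection numbers, which are positive.
\end{proof}

\section{Calculations at a fixed point}\label{FixedSec}
In this section we assume that $\dG$ fixes $\dx_0$. Here we show that $A$ is positively graded, and find a symplectic representation in degree 1.

Proposition \ref{Closed} gives $\Gamma^{\perp} = 0$. So $B_x$ is trivial and $H$ acts freely on the open orbit in $Y$.

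\subsection{Positivity}
The first estimate in the following proof is a form of the dimension estimate for central fibers in \cite{SW}.

\begin{proposition}\label{Positive}
\begin{enumerate}
\item \label{NoCurve} For a simple coroot $\check{\alpha}$, the intersection $\Gr^x \cap S_{\check{\alpha}}$ contains no curve lying in the neutral component of $\Gr_H$.
\item \label{DeltaPositive} We have $\Delta(\lambda) \geq 1$ for all $\lambda \neq 0$. Hence $A$ is nonnegatively graded, with only constants in degree 0.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $G/B$ is proper, $\gamma \mapsto \gamma^{-1} y$ identifies $\Gr^x$ with the $H(\cO)$-orbits of arcs in $Y$ that generically lie in the open orbit. The Jacobian of the action is an invariant section of the anticanonical bundle of $Y$. Let $k(\gamma) \geq 0$ be its order of vanishing on $\gamma^{-1}y$. Invariance gives
\begin{equation}\label{Jacobian}
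k(\gamma) = \langle 2\rho, \nu \rangle - \detV(\gamma) \quad \text{for } \gamma \in \Gr^x \cap S_{\nu}.
\end{equation}
Moreover $k$ vanishes only at the base point, which lies in $S_0$.

Let $Z \subset \Gr^x \cap S_{\nu}$ be an irreducible variety. If $\dim Z > 0$, its closure meets some $S_{\nu'}$ with $\nu' < \nu$ in a variety of dimension one less. There $k$ has dropped by at least 2. Iterating gives
\begin{equation}\label{Half}
2 \dim Z \leq k(Z).
\end{equation}
If equality holds with $k(Z) > 0$, then the iteration ends at the base point and its previous step is a curve as in \eqref{NoCurve}.

Next we show that $\Delta \geq 0$. Fix $\lambda$, and let $Y_n \coloneqq Y(\cO/z^n)$ for large $n$. Let $I \subset \Gr_H^{\lambda} \times Y_n$ consist of the pairs $(\gamma, (v', gB))$ with $\gamma^{-1}v' \in V(\cO)$. It is irreducible of dimension $\dim Y_n + d_H - d_V$. At a general point the Jacobian vanishes to some order $k < n$, and $\gamma \in g S_{\lambda^+}$ where $\lambda^+$ is the $G$-dominant conjugate of $\lambda$.

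The jets with Jacobian order $k$ form $H(\cO)$-orbits of codimension $k$, which by \eqref{Half} depend on at most $k/2$ parameters. So a general nonempty fiber of $I \rightarrow Y_n$ has dimension at least $d_H - d_V + k/2$. Lift the jet to an arc $\gamma_1^{-1} y$. Then multiplication by $\gamma_1$ embeds a dense open subset of the fiber in a single $\Gr^x \cap S_{\nu}$. By \eqref{Jacobian} the Jacobian order there is $k' = k + d_G - \detV$. Using \eqref{Half} again,
\[d_H - d_V + k/2 \leq k'/2, \quad \text{that is,} \quad \Delta(\lambda) \geq 0.\]
If \eqref{NoCurve} holds then equality forces $k = k' = 0$. Then $\gamma_1$ and $\gamma_1 \gamma$ are both the base point, so $\lambda = 0$. Thus \eqref{NoCurve} implies \eqref{DeltaPositive}, using Lemma \ref{Free} for the statement about $A$.

Finally suppose that there is a curve as in \eqref{NoCurve}, generically contained in $\Gr_H^{\lambda}$. Then $\lambda \neq 0$ and $\detV(\lambda) = 0$. The condition $\gamma \in g S_{\check{\alpha}}$ has codimension $d_G/2 - 1$ in $I$. Since the $H(\cO)$-orbit of $y$ is open in $Y_n$,
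\[1 \leq \dim (\Gr^x \cap \Gr_H^{\lambda} \cap S_{\check{\alpha}}) \leq 1 - \Delta(\lambda)/2.\]
So $\Delta(\lambda) = 0$. The $H(\cO)$-orbit of $v$ is open in $V(\cO)$, so $\Gr^x \cap \Gr_H^{\lambda}$ is a nonempty transverse fiber, of dimension $d_H - d_V = d_G(\lambda)/2$. For a boundary orbit $\lambda'$ the corresponding dimension is at most $d_G(\lambda')/2$, which is smaller.

The map from $\IC_{F^{\lambda}}$ to the shifted dualizing sheaf therefore sends $r^{\lambda}(\dx_1)$ to the class of a nonzero effective cycle on a projective variety. Hence $r^{\lambda}(\dx_1) \neq 0$. Each of its weights $\nu$ satisfies $\langle 2\rho, \nu \rangle = 0$, and its support meets some $S_{\nu'}$ with $\nu' \leq \nu$. Equation \eqref{Jacobian} forces $k = 0$ there, and $\nu = \nu' = 0$. So $r^{\lambda}(\dx_0) \neq 0$. This is impossible, since $\dx_0$ is fixed and $F^{\lambda}$ has no invariants.
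\end{proof}

\subsection{Simple root calculations}
Here we use a minimal parabolic to find a coweight of degree 1.

\begin{lemma}\label{Coweight}
If $H \neq 1$, there is an injective coweight $\lambda$ of $T_H$ such that
\begin{enumerate}
\item $\Delta(\lambda) = 1$,
\item \label{IsStabilizer} the image of $\lambda$ is the stabilizer of a point of $Y$,
\item \label{NotCoroot} if $-\lambda \in W\lambda$, then $2\lambda$ is not a coroot of $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $G$ is a torus, then the weights of $V$ form a basis of the weight lattice of $H$. Take $\lambda$ in the dual basis.

Otherwise choose a simple root $\alpha$ that is short in its simple factor, with minimal parabolic $P$. Let $\overline{y}$ be the image of $y$ in $V \times G/P$. Its stabilizer has a free open orbit on $P/B$, so it is $\mathbf{G}_a$ or $\Gm$. If it were the image of $u: \mathbf{G}_a \rightarrow H$, then a calculation in $\SL(2)$ would show that $u(c/z) \in \Gr^x \cap S_{\check{\alpha}}$ for all $c \neq 0$. This contradicts Proposition \ref{Positive}\eqref{NoCurve}.

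So the stabilizer is the image of an injective coweight $\lambda$, which we may conjugate into $T_H$. It fixes two points $y^{\pm}$ over $\overline{y}$, with tangent weights $\pm 1$ along the fiber. They lie in distinct $H$-orbits of codimension 1, and both have stabilizer $\lambda(\Gm)$. Summing the absolute values of the weights in $\frh/\frh_{\overline{y}} \simeq V \oplus \frg/\mathfrak{p}$ gives
\[2d_H(\lambda) = \sum |\langle \chi, \lambda \rangle| + d_G(\lambda) - 1,\]
which says that $\Delta(\lambda) = 1$.

For \eqref{NotCoroot}, use a maximal torus containing $\lambda$ in the Borel $B^+$ of $y^+$, labeled so that $\langle \alpha, \lambda \rangle = 1$. Suppose that $2\lambda$ is a coroot. Since $\alpha$ is short, $2\lambda = \check{\alpha}$ and $s_{\alpha}\lambda = -\lambda$. Suppose also that $w \in H$ conjugates $\lambda$ to $-\lambda$. Then $w s_{\alpha}$ centralizes $\lambda$, so $wy^- = (wv, ws_{\alpha}B^+)$ lies in the same component of $Y^{\lambda}$ as $y^+$. The $H$-saturation of this component is irreducible and misses the open orbit. It cannot contain two orbits of codimension 1.
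\end{proof}

\subsection{A symplectic quotient}
Take $\lambda$ as in Lemma \ref{Coweight}. If $-\lambda \in W\lambda$, let $F \coloneqq F^{\lambda}$ and $r \coloneqq r^{\lambda}$. Otherwise let $F \coloneqq F^{\lambda} \oplus F^{-\lambda}$ and $r \coloneqq (r^{\lambda}, r^{-\lambda})$. In both cases $r: \dM \rightarrow F$ has degree 1.

The brackets of its coordinates have degree 0, so they are constants by Proposition \ref{Positive}. They define an invariant skew form on $F^*$ for which $r$ is a Poisson map.

\begin{proposition}\label{Quotient}
This form is nondegenerate, and $F$ has a nonconstant homogeneous invariant polynomial.
\end{proposition}
\begin{proof}
We evaluate $r$ at a point over $t = \lambda$. Let $C$ be the image of $\lambda$. By Lemma \ref{Coweight}\eqref{IsStabilizer}, the admissible triple $(G^{\lambda}/C, H^{\lambda}/C, V^{\lambda})$ has trivial generic stabilizer. So by Proposition \ref{Closed} its dual has a point over 0 fixed by the maximal torus. Lemma \ref{Central} and Proposition \ref{Levi} turn this into a point $\dx \in \dM$ over $\lambda$, fixed by the kernel of $\lambda: \dT \rightarrow \Gm$. Thus the only possible weights of $r^{\lambda}(\dx)$ are $\lambda$, $0$, and $-\lambda$.

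The point $z^{\lambda}$ is an isolated $C$-fixed point in the closure of $\Gr_G^{\lambda}$. It corresponds to the character $F^{\lambda}_{\lambda}$ of the dual Levi. Near $z^{\lambda}$ the class $r^{\lambda}$ is a Thom class, so its contribution generates the localized rank 1 module of covariants with values in this character. By Lemma \ref{Central} that module contains a nowhere vanishing covariant. Hence the $\lambda$ component of $r^{\lambda}(\dx)$ is nonzero. Likewise the $-\lambda$ component is nonzero if $-\lambda \in W\lambda$. Otherwise it is zero, because $z^{-\lambda}$ is outside the support. The same statements hold for $r^{-\lambda}$ with the signs reversed.

We claim that $r(\dx)$ is not in the null cone of $F$.
\begin{enumerate}
\item[-] Suppose that $-\lambda \notin W\lambda$. If one of $r^{\pm \lambda}(\dx)$ has a nonzero component of weight 0, then it degenerates under $\dT$ to that component, whose orbit is closed. If neither does, then the invariant pairing of $r^{\lambda}(\dx)$ with $r^{-\lambda}(\dx)$ is nonzero.
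\item[-] Suppose that $-\lambda \in W\lambda$. Then $\detV(\lambda) = 0$, so $d_G(\lambda)$ is odd and 0 is not a weight of $F$. Thus $r(\dx)$ is a sum of two nonzero vectors of opposite weights, whose difference is not a root of $\dG$. Rescale by $\dT$ so that they have equal length. The Kempf--Ness criterion then shows that the orbit is closed.
\end{enumerate}

So there is a nonconstant homogeneous invariant $p$ on $F$ such that $Q \coloneqq p \circ r \in R^W$ satisfies $Q(\lambda) \neq 0$. Euler's identity gives $\partial_{\lambda} Q \neq 0$.

Suppose that the form has a nonzero radical. The radical is a subrepresentation, so it contains the coordinates of a covariant $a$ that is a nontrivial combination of the summands of $r$. Then $a_{\lambda}$ or $a_{-\lambda}$ is nonzero, and \eqref{Bracket} gives $\{Q, a\} \neq 0$. But $Q$ is a polynomial in the coordinates of $r$, so it commutes with the radical.
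\end{proof}

\section{Smoothness and neutrality}
Here we prove the main theorems, starting with our substitute for Hartogs' lemma.

\subsection{Poisson subvarieties of the zero fiber}
A closed subvariety is \emph{Poisson} if its ideal is preserved by all Hamiltonian derivations. It is then $\dG$-stable. In characteristic 0, derivations preserve irreducible components and singular loci, so these are again Poisson.

We use the slice theorem of \cite{Lu73} in the following form. A smooth affine variety with an action of a reductive group and only constant invariants is equivariantly isomorphic to the normal bundle of its closed orbit. Let $\dG'$ be the stabilizer of $\dx_0$, which is reductive because the orbit is closed.

\begin{proposition}\label{Hartogs}
If $H \neq 1$, then the fiber of $\dM$ over $0$ contains no nonempty Poisson subvariety of $\dM$.
\end{proposition}
\begin{proof}
Let $Z$ be a minimal one. It is smooth and irreducible, contains $\dx_0$, and has only constant invariants. So $Z \simeq \dG \times^{\dG'} U$, where $U$ has only constant invariants. In particular $U^*$ has no nonzero orthogonal summand.

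For $\xi \in \dg^e$, the differential of $\langle \mu, \xi \rangle$ on $Z$ at $\dx_0$ kills the tangent space of the orbit, so it lies in $U^*$. If it vanishes then so does its Hamiltonian vector $\xi \dx_0$, and $\xi \in \dg'$. Therefore $\dg^e/\dg'$ is isomorphic to a summand of $U^*$.

Extend $e$ to an $\mathfrak{sl}_2$-triple $(e, h', f')$ centralized by $\dG'$. As a representation of $\dG'$, the space $\dg^e$ is isomorphic to the sum of the 0 and 1 eigenspaces of $h'$. So the orthogonal representation $\dg^{h'}/\dg'$ is a summand of $U^*$, and must vanish. Then $h' \in \dg'$ centralizes $e$. Hence $e = h' = 0$ and $\dG' = \dG$.

Now Section \ref{FixedSec} applies. By Proposition \ref{Quotient} the Poisson algebra $\bC[F]$ is simple, so it injects into $\bC[Z]$. This gives a nonconstant invariant on $Z$, a contradiction.
\end{proof}

\subsection{Proof of smoothness}
Induct on $\dim G + \dim V$. If $H = 1$, then $G$ is a torus, $V = 0$, and $\dM$ is a point. If there is a nontrivial torus as in Lemma \ref{Central}, then Corollary \ref{Transfer} applies.

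Otherwise $(G^t, H^t, V^t)$ is a smaller admissible triple for every $t \neq 0$. The locus where $\dM$ is singular or its bracket is degenerate is a Poisson subvariety. By Corollary \ref{Transfer} it lies over 0. By Proposition \ref{Hartogs} it is empty.

\subsection{Proof of Theorem \ref{Structure}}
The group $\dG'$ centralizes $e$, and $h$ normalizes it by Proposition \ref{Closed}. Since $h$ contracts the centralizer of $e$ onto the centralizer of the triple, and $\dG'$ is reductive, $\dG'$ centralizes the triple.

A torus of $\dG'$ containing $\dT_X$ lies in the centralizer $\check{L}$ of $\dT_X$, and centralizes a principal triple there. So it is central in $\check{L}$ and lies in $\dT$. By Proposition \ref{Closed} it equals $\dT_X$.

Let $E$ be the symplectic normal space at $\dx_0$. The radical of the symplectic form on $\dg \dx_0$ is $\dg^e/\dg'$, so the full normal space is $E \oplus (\dg^e/\dg')^*$. Now apply the slice theorem to $\dG \times \Gm$.

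\subsection{Proof of Theorem \ref{Main}}
By \eqref{Chart} the generic stabilizer is the connected torus $\dT'$, and the invariant rational functions come from $\frt_H/W$. They commute by \eqref{Bracket}. The moment image contains $e$. It remains to show that the twisted $\Gm$-action has weight 1 on $E$.

This action scales the form with weight 2. So it is the product of the scaling action with a coweight $\zeta$ of $\Sp(E)$ that commutes with $\dG'$. The quadratic Hamiltonian of $\zeta$ extends by Theorem \ref{Structure} to an invariant of degree 2 on $\dM$, that is, to a linear function $\eta \in R^W$.

By \eqref{Bracket} the flow of $\eta$ is the grading of $A$ that gives weight $\eta(\lambda)$ to the component of $z^{\lambda}$. It fixes $\dx_0$, acts on $E$ by $\zeta$, and acts trivially on $\dg^e/\dg'$. Let $P_F(q,u)$ be the Hilbert series of $A_F$, where $q$ records the degree and $u$ the $\eta$-weight. Only finitely many powers of $u$ occur. Since $\Delta(-\lambda) = \Delta(\lambda)$, Lemma \ref{Free} gives
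\begin{equation}\label{Symmetry}
P_{F^*}(q,u) = P_F(q,u^{-1}).
\end{equation}

Now regrade $A$ by $\pm \eta$ so that $E$ has weight 1. Apply the slice theorem with the torus generated by the flow included. It identifies $A_F$ with the $\dG'$-invariants in $F \otimes \Sym(E^* \oplus \dg^e/\dg')$, where $F$ is graded by $h$. Each graded piece of $E^* \oplus \dg^e/\dg'$ is self-dual under $\dG'$ and $\zeta$. Opposite eigenspaces of $h$ on $F$ are isomorphic under $\dG'$. So the regraded series also satisfies \eqref{Symmetry}.

The two symmetries together give $P_F(q,u) = P_F(q,q^2u)$. Hence $P_F$ is independent of $u$ for all $F$. Therefore $\eta = 0$ and $\zeta$ is trivial, as desired.

\subsection{Proof of Corollary \ref{Linear}}
By Lemma \ref{Free} the $\Gm$-action contracts $\dM$ to a point. So $\dG' = \dG$ and $\dM = E$, with linear functions in degree 1. The same lemma lists the covariants of degree 1.

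\subsection{Examples}
Let $G = \GL(2n)$, $H = \GL(n) \times \GL(n)$, and $V = 0$. The generic Borel stabilizer is a torus, so $e = 0$. For $\lambda = (a,b)$, Equation \eqref{Delta} becomes
\[\Delta(\lambda) = \sum_{j \in \bZ} \big(\#\{i : a_i > j\} - \#\{i : b_i > j\}\big)^2.\]
So an irreducible representation has $\dG'$-invariants exactly when its highest weight has the form $(a_1,a_1,\dots,a_n,a_n)$, and then they form a line. Thus $\dG'$ acts irreducibly on $\bC^{2n}$, preserves a symplectic form, and has the same invariants as $\Sp(2n)$. Hence $\dG' = \Sp(2n)$. There are two covariants of degree 1 with values in $\bC^{2n}$, and \eqref{Chart} gives $\dim E = 4n$. Therefore
\[\dM \simeq T^*(\GL(2n) \times^{\Sp(2n)} \bC^{2n}).\]

Next let $G = (\GL(4) \times \GL(2))/\Gm$ and $H = (\GL(2) \times \GL(2))/\Gm$, where $H$ is block diagonal in $\GL(4)$ and its first factor maps to $\GL(2)$. Then $\Delta$ is the previous function plus $|a_1 - a_2|$. Corollary \ref{Linear} gives
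\[\dM \simeq (\Lambda^2 \bC^4 \otimes \bC^2) \oplus \bC^4 \oplus (\bC^4)^*,\]
the representation attached to this model in \cite{WZ}.

\appendix

\section{Disconnected stabilizers}
Theorem \ref{Main} fails without the connectedness hypothesis. Let $G = \SL(2)$, let $H$ be a maximal torus, and let $V = 0$. The generic stabilizer of $H$ on $\mathbf{P}^1$ has order 2. Accordingly $\Delta$ takes only even values, and Lemma \ref{Coweight} fails. By \cite{GR},
\[A \simeq \bC[T^*(\PGL(2)/\check{N})] \quad \text{and} \quad \dM \simeq \bC^4/\{\pm 1\}.\]
This variety is still smooth and symplectic away from the zero fiber, but its singular point is a Poisson subvariety.

\end{document}
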